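\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\Lo}{\mathcal L_\circ}
\newcommand{\bk}{\mathsf b}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Mixing pseudo-rotations]{Pseudo-rotations with moderately Liouvillean
rotation number can be mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

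\begin{abstract}
We construct area preserving $C^\infty$ diffeomorphisms of the closed disk which are
mixing and have only one periodic point, hence zero topological entropy. This solves a
problem of Fayad and Katok. It also shows that Bramham's $C^0$-rigidity theorem for
pseudo-rotations, which is known to extend to all non-Brjuno rotation numbers, does not
extend to all Liouville numbers. The rotation number can be any irrational for which the
denominator $q_{n+1}$ grows faster than every power of $q_n$ and more slowly than every
stretched exponential of $q_n$. We prescribe all the renormalizations of the map, each as
a short word in commutators of shears and maps close to the identity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of results}
A transformation $\varphi$ preserving a probability measure $\mu$ is \emph{mixing} if
$\mu(\varphi^{-m}(A)\cap B)\to\mu(A)\mu(B)$ for all measurable sets $A,B$. On surfaces of
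positive genus, mixing for a smooth area form is compatible with zero entropy, by work of
Kochergin \cite{Ko}. On the closed unit disk $D$, the method of Anosov and Katok \cite{AK}
reaches weak mixing, but it yields maps with a sequence of iterates tending to the identity.
Such maps are called \emph{$C^0$-rigid}, and they are never mixing. Fayad and Katok
\cite[Problem 3.1]{FK} asked whether one can do better.

\begin{quest}\label{Q:mixing}
Can a smooth area preserving diffeomorphism of $D$ with zero entropy be mixing?
\end{quest}

The structure theory of Franks and Handel \cite{FH} reduces the case of zero topological
entropy to the following maps; see \cite{AFLXZ}.

\begin{definition}
A $C^\infty$ diffeomorphism of $D$ preserving area and orientation is an \emph{irrational
pseudo-rotation} if its set of periodic points is $\{0\}$. Its \emph{rotation number}
$\alpha$ is that of its restriction to $\partial D$.
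\end{definition}

Let $p_n/q_n$ be the convergents of $\alpha$. For Diophantine $\alpha$, Herman's last
geometric theorem \cite{FKr} provides invariant circles, which exclude mixing. Every
Liouville number is the rotation number of a weakly mixing map \cite{FS}. Bramham \cite{Br}
proved that a pseudo-rotation is $C^0$-rigid if for each $k$ there is a fraction $p/q$ with
\begin{equation}\label{E:Bramham}
 |\alpha-p/q|<e^{-kq}.
\end{equation}
Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ} weakened this hypothesis to the
non-Brjuno condition $\sum q_n^{-1}\log q_{n+1}=\infty$, for $C^2$ maps, and Wang and Yu
\cite{WY} lowered the regularity to $C^{1,\beta}$. What remained was the following; see
\cite[Question 2]{Br} and \cite[Questions 3 and 4]{AFLXZ}.

\begin{quest}\label{Q:rigid}
Does $C^0$-rigidity hold for all irrational pseudo-rotations, or at least for all those
with Liouville rotation number?
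\end{quest}

Counterexamples are known in low regularity: homeomorphisms in \cite{AFLXZ}, and maps of
class $C^1$ or $C^{1,\beta}$, $\beta<1$, in the work of Liu, Wang and Yu \cite{LWY,WY}. These
rely on an invariant circle with Denjoy dynamics, and they are not mixing. In \cite{WY} the
question is recorded as open in class $C^k$ for every $k\ge2$. The existence of a mixing
pseudo-rotation is asked in \cite{AFLXZ} even for homeomorphisms.

We settle both questions in class $C^\infty$. Let $\Lo$ be the set of irrational numbers
for which
\begin{equation}\label{E:class}
 \frac{\log q_{n+1}}{\log q_n}\to\infty
 \qquad\text{and}\qquad
 \frac{\log\log q_{n+1}}{\log q_n}\to0 .
\end{equation}

\begin{remark}
The elements of $\Lo$ are both Liouville and Brjuno numbers, and they are dense in $\R$.
See appendix \ref{S:dense}.
\end{remark}

\begin{theorem}\label{T:main}
For every $\alpha\in\Lo$ there is an irrational pseudo-rotation $\varphi:D\to D$ with
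rotation number $\alpha$ which is mixing for Lebesgue measure. There are also mixing area
preserving $C^\infty$ diffeomorphisms of the closed annulus with no periodic point, and of
the sphere with exactly two.
\end{theorem}

\begin{corollary}\label{C:entropy}
The disk and the sphere carry mixing area preserving $C^\infty$ diffeomorphisms with zero
topological entropy.
\end{corollary}

\begin{proof}
By Katok \cite{Ka}, a $C^2$ diffeomorphism of a closed surface with positive topological
entropy has infinitely many periodic points. This handles the sphere. Our disk map agrees
with a rotation to infinite order along $\partial D$, so it extends to a diffeomorphism of
the sphere with two periodic points.
\end{proof}

So the answer to question \ref{Q:mixing} is yes, and the answer to question \ref{Q:rigid}
is no. The next statement limits how far \eqref{E:Bramham} can be relaxed. It also rules
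out the polynomial bound on derivatives asked about in \cite[Question 4]{AFLXZ}; for $C^1$
maps this was done in \cite{LWY}, by the same deduction.

\begin{corollary}\label{C:nonrigid}
Let $\epsilon(q)\ge0$ be any sequence tending to $0$. There is an irrational
pseudo-rotation $\varphi$ which is not $C^0$-rigid, although for each $k$ the inequality
\[
 |\alpha-p/q|<e^{-kq^{\epsilon(q)}}
\]
has infinitely many solutions. Moreover
$\limsup_m m^{-k}\|D\varphi^m\|_\infty=\infty$ for every $k$.
\end{corollary}

\begin{proof}
Take $\alpha$ from lemma \ref{L:dense} and $\varphi$ from theorem \ref{T:main}. Mixing
forces $d_{C^0}(\varphi^m,\id)\ge1$ for all large $m$. By the displacement estimate in
\cite{AFLXZ}, a pseudo-rotation $g$ whose rotation number is within $t$ of an integer
satisfies $d_{C^0}(g,\id)\le t^{1/2}(1+2\|Dg\|_\infty)$. Hence
$\|D\varphi^{q_n}\|_\infty\ge q_{n+1}^{1/2}/3$ for large $n$, and \eqref{E:class} applies.
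\end{proof}

We do not enlarge the set of rotation numbers known to force rigidity, and there is still
a gap between $\Lo$ and the non-Brjuno numbers.

\begin{quest}
Let $0<\epsilon<1$. Must an irrational pseudo-rotation be $C^0$-rigid if
$\log q_{n+1}\ge q_n^{\epsilon}$ for infinitely many $n$?
\end{quest}

\subsection{Using short words to undo renormalization}
We work on an annulus. The map $f$ will have renormalizations $g_n$, which are rescalings
of $f^{q_n}$, with rotation numbers $\alpha_n\approx q_n/q_{n+1}$. On most of the annulus
$g_n$ is a slow rotation conjugated by a high power of an approximate baker's map. This
produces mixing at the times between $q_n$ and $q_{n+1}$. The difficulty is to make $f$
smooth while every $g_n$ is far from a rotation.

Suppose that $g_{n+1}$ is, up to a rotation, a word $w_T\cdots w_1$ in maps supported in
squares. Insert the $w_j$ into $T$ different fundamental domains of the rotation by
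$\alpha_n$. The resulting map has renormalization $g_{n+1}$, but it oscillates at the very
small scale $\alpha_n$. The main observation is that if the $w_j$ are commutators of shears,
then all the inserted copies together form a word of length $O(\log(1/\alpha_n))$ in one
fixed map $E$ and a few maps of size about $\alpha_n$. This bound does not involve $T$,
because the data of the $w_j$ are stored in the small maps. As $E$ is itself a product of
commutators of shears, the step can be repeated. In the end the deep renormalizations enter
$f$ only through terms which are small in every $C^r$ norm.

Several ingredients come from elsewhere. Building examples by inverting renormalization
goes back to Yoccoz \cite{Yo}. Lemma \ref{L:return} is a version of the concatenation of
``plugins'' of Berger, Gourmelon and Helfter \cite{BGH}, who also amplify small maps by
conjugation. Shears are used as generators by Berger and Turaev \cite{BT}. Encoding maps
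in short words by contractions and commutators is the basis of the distortion theorems of
Calegari and Freedman \cite{CF} and Avila \cite{Av}. The map $E$ uses Herman's formula
\cite{He} for a twist map with a prescribed invariant graph.

\section{Preliminaries}\label{S:prelim}
Let $X=\R\times[0,1]$, $S_t(x,y)=(x+t,y)$ and $S=S_1$. The annulus $\A=X/S$ has the
fundamental domain $Q=[0,1)\times[0,1]$. We write composition as juxtaposition. Let $\G$
be the group of area and orientation preserving $C^\infty$ diffeomorphisms of $X$ that
commute with $S$. Each $g\in\G$ induces an area preserving bijection $\bar g$ of $Q$.

Fix $\alpha\in\Lo$, which we may take in $(0,1)$. Put $\alpha_0=\alpha$ and
$1/\alpha_n=a_n+\alpha_{n+1}$, with $a_n\in\N$ and $0<\alpha_{n+1}<1$. Starting from
$p_{-1}=q_0=1$ and $p_0=q_{-1}=0$, we have $p_{n+1}=a_np_n+p_{n-1}$,
$q_{n+1}=a_nq_n+q_{n-1}$, and
\begin{equation}\label{E:cf}
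 p_{n-1}q_n-p_nq_{n-1}=(-1)^n,\qquad
 \alpha=\frac{p_n+p_{n-1}\alpha_n}{q_n+q_{n-1}\alpha_n}.
\end{equation}
The symbol $a_n^{o(1)}$ stands for a quantity which is $O(a_n^\epsilon)$ for every
$\epsilon>0$. By \eqref{E:class}, $\log a_n\sim\log q_{n+1}$, and
\begin{equation}\label{E:scales}
 n,\quad a_{n-1},\quad q_n,\quad \log a_{n+1}\quad\text{are all } a_n^{o(1)}.
\end{equation}

The proof of mixing uses only the following existence statement, which is proved in
section \ref{S:existence}.

\begin{theorem}\label{T:exist}
There is an area preserving $C^\infty$ diffeomorphism $f$ of $\A$, agreeing with the
rotation by $\alpha$ to infinite order along $\partial\A$, with the following structure.
For all $n$ from some $n_0$ on, there are $g_n,\Gamma_n\in\G$, an integer
$L_n\ge\log_2a_n$, and a smooth covering $\pi_n:X\to\A$ with constant Jacobian, such that:
\begin{itemize}
\item[(a)] \textbf{Renormalization:} The deck group of $\pi_n$ is generated by
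$S^{q_n}g_n^{q_{n-1}}$, and
\[
 \pi_ng_n=f^{q_n}\pi_n,\qquad \pi_nS=f^{-q_{n-1}}\pi_n .
\]
\item[(b)] \textbf{Rotation zone:} If $0\le\theta\le1-n^{-3}$ then
\[
 g_n\Gamma_n(\theta-\alpha_n,y)=\Gamma_n(\theta,y),\qquad
 \pi_{n+1}(-\theta/\alpha_n,y)=\pi_n\Gamma_n(\theta,y).
\]
\item[(c)] \textbf{Digit property:} Let $\B_n$ be the partition of $Q$ into squares of
side $2^{-L_n}$. There is a step function $\omega_n:\R\to\B_n$ of period $4^{-L_n}$, taking
all values with equal frequency, and a set $Q_n\subset Q$ of area $1-o(1)$, such that
\[
 \Gamma_n(\theta,y)\in S^{\lfloor\xi\rfloor}\big(\omega_n(\xi)\big)
 \quad\text{for }(\theta,y)\in Q_n,\quad\text{where }\xi=\theta^2+q_ny .
\]
\item[(d)] \textbf{Bounds:} We have $g_n(Q)\subset S^{-1}Q\cup Q\cup SQ$, the map
$\Gamma_n$ changes the first coordinate by at most $2q_n$, and
$2^{-L_n}\prod_{j=n_0}^{n-1}\Lip(\Gamma_j)\to0$.
\end{itemize}
\end{theorem}

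For $z\in Q$ write $g_nz=S^{d(z)}\bar g_nz$, and set $\tau_n(z)=q_n+d(z)q_{n-1}$. By (d),
$|\tau_n-q_n|\le q_{n-1}=o(q_n)$. The next lemma says that $f$ is a tower of height
$\tau_n$ over $\bar g_n$.

\begin{lemma}\label{L:tower}
Every $p\in\A$ can be written in exactly one way as $p=f^{l_n}\pi_n(z_n)$ with $z_n\in Q$
and $0\le l_n<\tau_n(z_n)$. If $p$ is uniformly distributed, the law of $(l_n,z_n)$ is
within $o(1)$ in total variation of the uniform law on $\{0,\dots,q_n-1\}\times Q$.
The map $f$ has no periodic point.
\end{lemma}

\begin{proof}
By (a), $f^{\tau_n(z)}\pi_n(z)=\pi_n(\bar g_nz)$. So the points that can be written in this
way form a set invariant under $f^{\pm1}$. It contains
$f^{-iq_{n-1}}\pi_n(Q)=\pi_n(S^iQ)$ for all $i\in\Z$, so it is $\A$.

Suppose $f^m\pi_n(z)=\pi_n(z')$ with $z,z'\in Q$ and $m\ge0$. Write $m=kq_n-jq_{n-1}$. Then
$\pi_n(S^jg_n^kz)=\pi_n(z')$. After adding a multiple of $(q_n,q_{n-1})$ to $(j,k)$ we have
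$z'=S^jg_n^kz$. Thus $z'=\bar g_n^kz$, and $-j$ is the $k$-th Birkhoff sum of $d$ at $z$.
So $m$ is the $k$-th Birkhoff sum of the positive function $\tau_n$. Hence either $m=0$ and
$z'=z$, or $m\ge\tau_n(z)$. This proves uniqueness. It also shows that any period of $f$ is
at least $q_n-q_{n-1}$ for every $n$, so there is none. Since $\pi_n$ has constant
Jacobian, $(l_n,z_n)$ is uniform on $\{0\le l<\tau_n(z)\}$, which gives the remaining claim.
\end{proof}

\section{Proof of mixing}\label{S:mixing}
Here we deduce theorem \ref{T:main} from theorem \ref{T:exist}. The substance is the
following.

\begin{theorem}\label{T:mixing}
The map $f$ of theorem \ref{T:exist} is mixing.
\end{theorem}

We regard $l_n$ and $z_n$ as random variables on $\A$, and write $[z_n]$ for the element of
$\B_n$ containing $z_n$. Define $(\theta_n,y_n)\in Q$ and $e_n,k_n\in\Z$ by
\[
 \Gamma_n(\theta_n,y_n)=S^{e_n}z_n,\qquad k_n=\lceil\theta_n/\alpha_n\rceil,
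\]
and put $\xi_n=\theta_n^2+q_ny_n$. As $\bar\Gamma_n$ preserves area, the law of
$(l_n,\theta_n,y_n)$ is also within $o(1)$ of the uniform law on
$\{0,\dots,q_n-1\}\times Q$.

\begin{proof}[Proof of theorem \ref{T:mixing}]
Let $\phi,\psi$ be real continuous functions on $\A$ with $\int\phi=0$. It suffices to
show that $\int(\phi\circ f^m)\psi\to0$. There are five steps.

\textbf{Step 1:} \emph{Passing from one tower to the next.}
Suppose that $n$ is large and
\begin{equation}\label{E:good}
 n^{-2}\le\theta_n\le1-n^{-2}.
\end{equation}
Let $z=(k_n-\theta_n/\alpha_n,y_n)\in Q$, $l=l_n+e_nq_{n-1}+k_nq_n$ and
\[
 J_n(x,y)=S^{-e_n}\Gamma_n\big(\alpha_n(k_n-x),y\big).
\]
Then $J_n(z)=z_n$, and (a) and (b) give
\begin{equation}\label{E:change}
 f^{l}\pi_{n+1}=f^{l_n}\pi_nJ_n\quad\text{on the unit ball about $z$ in $X$}.
\end{equation}
By (d), $|e_n|\le2q_n+1$, so $l=\theta_nq_{n+1}+O(q_n^2)$. By \eqref{E:good} and
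\eqref{E:scales}, this lies in $[0,q_{n+1}-q_n)$. Uniqueness in lemma \ref{L:tower} gives
$z_{n+1}=z$ and
\begin{equation}\label{E:floor}
 l_{n+1}=l_n+e_nq_{n-1}+k_nq_n=\big(\theta_n+o(1)\big)q_{n+1}.
\end{equation}

\textbf{Step 2:} \emph{The pair $(l_n,[z_n])$ nearly determines the point.}
The density of $\theta_n$ is bounded uniformly in $n$. By the Borel--Cantelli lemma, almost
every $p$ satisfies \eqref{E:good} for all $n\ge n_1(p)$. We have
$\Lip(J_j)\le\Lip(\Gamma_j)$ and $\Lip(\Gamma_j)\ge1$. So by (d) the successive images of
$[z_n]$ under $J_{n-1},\dots,J_{n_1}$ all have diameter $o(1)$ as $n\to\infty$. By
\eqref{E:change}, the diameter of $f^{l_n}\pi_n([z_n])$ tends to $0$.

For $0\le l<q_n$ and $b\in\B_n$, let $\phi_n(l,b)$ be the value of $\phi\circ f^l\pi_n$ at
the center of $b$. Put $\phi_n(l,b)=0$ for other $l$, and define $\psi_n$ in the same way.
By bounded convergence,
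\begin{equation}\label{E:approx}
 \phi_n(l_n,[z_n])\to\phi,\qquad\psi_n(l_n,[z_n])\to\psi\qquad\text{in }L^1(\A).
\end{equation}

\textbf{Step 3:} \emph{The floors are equidistributed.}
Given $\theta$, the number $\theta^2+q_ny$ with $y$ uniform in $[0,1]$ is uniform in
$[\theta^2,\theta^2+q_n]$. So up to an error $o(1)$ in total variation, we may treat
$l_n$, $\theta_n$, $\lfloor\xi_n\rfloor$ and the fractional part $\{\xi_n\}$ as independent
and uniform, with $\lfloor\xi_n\rfloor\in\{0,\dots,q_n-1\}$. With probability $1-o(1)$ we
have $e_n=\lfloor\xi_n\rfloor$, $[z_n]=\omega_n(\{\xi_n\})$ and \eqref{E:floor}.

Fix $l_n$ and $\{\xi_n\}$, and write $l_n+\lfloor\xi_n\rfloor q_{n-1}=i+jq_n$ with
$0\le i<q_n$. Then $i$ is uniform, because $q_{n-1}$ and $q_n$ are coprime. Also
$0\le j\le q_{n-1}=o(a_n)$. So given $\lfloor\xi_n\rfloor$, the law of $j+k_n$ is within
$o(1)$ of the uniform law on $\{0,\dots,a_n-1\}$. Hence the law of $i+(j+k_n)q_n$ is
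within $o(1)$ of a law that does not depend on $l_n$ and $\{\xi_n\}$.

Thus $l_{n+1}$ and $(l_n,[z_n])$ are independent up to $o(1)$ in total variation. By
\eqref{E:approx} and $\int\phi=0$, it follows that
\[
 \sup_{\Upsilon:\Z\to[-1,1]}\Big|\int\phi\cdot\Upsilon(l_{n+1})\Big|\to0 .
\]
Let $\bar\phi_n(l)$ be the mean of $\phi_n(l,\cdot)$ over $\B_n$. Lemma \ref{L:tower},
\eqref{E:approx} and the last display, with $n-1$ in place of $n$, give
\[
 \int|\bar\phi_n(l_n)|=\int\phi\cdot\sgn\bar\phi_n(l_n)+o(1)=o(1).
\]
Replace $\phi_n$ by $\phi_n-\bar\phi_n$. These functions are still uniformly bounded and
satisfy \eqref{E:approx}, and now
\begin{equation}\label{E:zero}
 \sum_{b\in\B_n}\phi_n(l,b)=0\qquad\text{for every }l.
\end{equation}

\textbf{Step 4:} \emph{Decorrelation at one level.}
For $m\ge0$ write $l_n+m=kq_n+l'$ with $0\le l'<q_n$, and put $s=k\alpha_n$. These three
quantities depend only on $l_n$ and $m$. Let
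\[
 Y_n(m)=\{p\in\A:\ k\ge1,\ \theta_n+s<1\}.
\]
We claim that
\begin{equation}\label{E:decor}
 \sup_{m\ge0}\Big|\int_{Y_n(m)}(\phi\circ f^m)\psi\Big|\to0\qquad\text{as }n\to\infty.
\end{equation}
After removing from $Y_n(m)$ a set of measure $o(1)$, uniformly in $m$, we may assume that
$\theta_n+s\le1-n^{-3}$, that $(\theta_n,y_n)$ and $(\theta_n+s,y_n)$ lie in $Q_n$, and
that $q_{n-1}\le l'<q_n-q_{n-1}$. By (a) and (b),
\[
 f^m(p)=f^{l'}\pi_n(g_n^kz_n)=f^{l'}\pi_nS^{-e_n}\Gamma_n(\theta_n+s,y_n).
\]
Put $\xi'=\xi_n+2s\theta_n+s^2$ and
$d=\lfloor\xi'\rfloor-\lfloor\xi_n\rfloor\in\{0,1\}$. By (a) and (c), the point $f^m(p)$
lies on floor $l'-dq_{n-1}$ of the $n$-th tower, over the square $\omega_n(\xi')$.

Now apply \eqref{E:approx}. Since $f$ preserves area, the error is $o(1)$ uniformly in $m$.
So, up to $o(1)$, the integral in \eqref{E:decor} is $1/q_n$ times a sum of terms
\[
 \int_0^1\psi_n\big(l,\omega_n(\xi)\big)
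 \int_0^{1-s}\phi_n\big(l'-dq_{n-1},\,\omega_n(\xi+2s\theta+s^2)\big)\,d\theta\,d\xi ,
\]
one for each value $l\in[0,q_n)$ of $l_n$ with $\alpha_n\le s<1$. Here we replaced the
integral in $y$ by an integral in $\xi\in[0,1]$. This is allowed because, for fixed
$\theta$, the integrand has period $1$ in $\xi=\theta^2+q_ny$.

Fix $\xi$. The interval $[0,1-s)$ splits into at most two intervals on which $d$ is
constant. On each of them the inner integrand is periodic in $\theta$ with period
$4^{-L_n}/(2s)\le1/a_n$, and it has mean zero by \eqref{E:zero}. So the inner integral is
$O(1/a_n)$. This proves \eqref{E:decor}.

\textbf{Step 5:} \emph{Two levels cover each time.}
Given $m$, choose $n$ with $q_n\le m<q_{n+1}$, and let $t=m/q_{n+1}$. In the definition of
$Y_n(m)$ we have $k\ge1$ and $s=t+o(1)$. So $Y_n(m)$ differs from $\{\theta_n<1-t\}$ by a
set of measure $o(1)$. In the definition of $Y_{n+1}(m)$ we have $k\le2$, so $s=o(1)$. So
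$Y_{n+1}(m)$ differs by measure $o(1)$ from $\{l_{n+1}\ge(1-t)q_{n+1}\}$, and by
\eqref{E:floor} also from $\{\theta_n\ge1-t\}$. Thus $Y_n(m)$ and $Y_{n+1}(m)$ partition
$\A$ up to measure $o(1)$ as $m\to\infty$. Applying \eqref{E:decor} to both finishes the
proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{T:main}]
Lemma \ref{L:tower} and theorem \ref{T:mixing} give the statement for the annulus. The map
$(x,y)\mapsto z=\sqrt y\,e^{2\pi ix}$ from $\A$ to $D$ has constant Jacobian. Write
$f(x,y)=(x+\alpha+r_1,y+r_2)$, with $r_1,r_2$ flat along $\partial\A$. The induced map is
\[
 \varphi(z)=z\,e^{2\pi i(\alpha+r_1)}\sqrt{1+r_2/y}.
\]
Smooth functions on $\A$ that are flat along $y=0$ descend to smooth functions on $D$ that
are flat at $0$. So $\varphi$ is a $C^\infty$ diffeomorphism, and it has the required
properties. Collapsing the other boundary circle too gives the map of the sphere.
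\end{proof}

\section{Proof of theorem \ref{T:exist}}\label{S:existence}
Throughout, $n$ is large. Constants $C$ are absolute and constants $C_r$ depend only on
$r$. We write $|g|_r=\|g-\id\|_{C^r}$. A bound $a_n^{o(1)}$ on a $C^r$ norm is asserted for
each fixed $r$, with no uniformity in $r$.

\subsection{Generating functions}
Let $P$ be a smooth function on $X$ with bounded derivatives, flat along $\partial X$, with
$1+\partial_1\partial_2P\ge c$ for some $c\in(0,1]$. The maps
$(x',y)\mapsto(x'+\partial_2P,y)$ and $(x',y)\mapsto(x',y+\partial_1P)$ are diffeomorphisms
of $X$ with the same Jacobian. So the equations
\[
 x=x'+\partial_2P(x',y),\qquad y'=y+\partial_1P(x',y)
\]
define an area preserving diffeomorphism $G_P:(x,y)\mapsto(x',y')$, supported in $\supp P$.
The chain rule gives, for $r\ge1$,
\begin{equation}\label{E:gen}
 |G_P^{\pm1}|_r\le C_r\big(c^{-1}+\|P\|_{C^{r+1}}\big)^{C_r}\|P\|_{C^{r+1}} .
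\end{equation}
We also use the standard estimate, for $g,h\in\G$ with $|g|_r\le1$,
\begin{equation}\label{E:conj}
 |hgh^{-1}|_r\le C_r\big(1+|h|_{r+1}+|h^{-1}|_{r+1}\big)^{C_r}|g|_r .
\end{equation}

The mean displacement $g\mapsto\int_Q(x\circ g-x)$ is a homomorphism $\G\to\R$. Let $\G_0$
be the group of those elements of its kernel that agree with the identity to infinite order
along $\partial X$. Call $w\in\G$ \emph{cellular}, with \emph{offset} $c\in\{0,\frac12\}$,
if it agrees with the identity to infinite order along $\partial X$ and is the identity near
the segment $x=c$. Such a map preserves the square $S_cQ$, so it lies in $\G_0$.

\begin{lemma}\label{L:frag}
Each $\zeta\in\G_0$ with $|\zeta|_1$ small enough is a product $\zeta'\zeta''$ of cellular
maps with offsets $0$ and $\frac12$. They depend continuously on $\zeta$ in the $C^\infty$
topology, and $|\zeta'|_r+|\zeta''|_r\le C_r(1+|\zeta|_r)^{C_r}|\zeta|_r$ for $r\ge1$.
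\end{lemma}

\begin{proof}
On the graph of $\zeta$, with coordinates $(x',y)$, the form $(y'-y)dx'+(x-x')dy$ is
closed. Let $P$ be its primitive vanishing on $y=0$. Then $P$ is periodic, and constant on
$y=1$. The mean displacement of $\zeta$ is
$-\int_Q\partial_2P\,(1+\partial_1\partial_2P)=-P(\cdot,1)$, so this constant is $0$. Thus
$\zeta=G_P$. Fix a $1$-periodic function $\chi(x')$ equal to $0$ near $\Z$ and to $1$ near
$\frac12+\Z$. Take $\zeta'=G_{\chi P}$ and $\zeta''=\zeta'^{-1}\zeta$. The estimate follows
from \eqref{E:gen} and the chain rule, since the components of $dP$ are, up to sign, those
of $\zeta-\id$ in the coordinates $(x',y)$.
\end{proof}

\subsection{Commutators of shears}
The shears of $\R^2$ with \emph{profiles} $u$ and $v$ are
\[
 V_u(x,y)=(x,y+u(x)),\qquad U_v(x,y)=(x+v(y),y).
\]
Write $[V,U]=VUV^{-1}U^{-1}$. With $\Sigma=\supp u\times\supp v$, one checks directly that
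\begin{equation}\label{E:supp}
 \supp[V_u,U_v]\subset\Sigma\cup V_u\Sigma\cup U_v\Sigma .
\end{equation}

\begin{definition}
A \emph{letter} is a map $[V_u,U_v]^{\pm1}$ supported in $(0,1)^2$, where
$u,v\in C_c^\infty((0,1))$ have integral zero and $|u|,|v|<1$. Its \emph{type} is the pair
$(v,\pm)$. It has \emph{margin} $\kappa$ if $u,v$ are supported in $[\kappa,1-\kappa]$ and
the letter is supported in $[\kappa,1-\kappa]^2$.
\end{definition}

An area preserving map supported in $(0,1)^2$ is regarded as a cellular element of $\G$,
with offset $0$, by periodic extension. Let $z_*=(\frac12,\frac12)$ and
$N_\delta=z_*+[-\delta,\delta]^2$. Let
\[
 \bk(x,y)=\big(2x-\lfloor2x\rfloor,\ (y+\lfloor2x\rfloor)/2\big)
\]
be the baker's map of $Q$. The next two lemmas are proved in appendices \ref{S:saddle} and
\ref{S:baker}.

\begin{lemma}\label{L:saddle}
There are $\delta_*>0$ and a product of letters $E$ such that:
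\begin{itemize}
\item[(i)] $E(z_*+(x,y))=z_*+(2x,y/2)$ on $N_{\delta_*}$.
\item[(ii)] For every $t>0$ the following holds once $\delta$ is small enough. If
$z=z_*+(x,y)\in N_\delta$, $0\le s\le t\log_2(1/\delta)$ and $2^s|x|>\delta$, then
$E^sz\notin N_\delta$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{L:baker}
For every large even $M$ there is a product $\beta_M$ of at most $M^C$ letters which equals
$\bk$ outside a set of area $C/M$. These letters have at most $C$ types, they have margin
$2/M$, and their profiles have $C^r$ norm at most $C_rM^{3r}$.
\end{lemma}

\subsection{The conjugacies}\label{S:conj}
Let $K\ge2$ be an absolute integer constant, to be fixed in section \ref{S:short}. Put
$L_{-1}=2$ and
\[
 L_n=L_{n-1}^K+\lceil\log_2a_n\rceil,\quad T_n=L_n^K,\quad M_n=2L_n^2,\quad
 \kappa_n=1/M_{n+1}.
\]
Note that $L_{n-1}\ge n$. By \eqref{E:scales}, the ratios $x_n=\log L_{n+1}/\log a_n$
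satisfy $x_n\le o(1)x_{n-1}+o(1)$, so they tend to $0$.

Put $\delta_n=a_n^{-1/t_n}$, where $t_n\to\infty$ so slowly that
$\delta_n\le\min(1/n,\delta_*/2)$ and lemma \ref{L:saddle}(ii) applies with $t=t_n$ and
$\delta=\delta_n$. It then applies for all $0\le s\le\log_2a_n$. In summary,
\begin{equation}\label{E:tame}
 T_{n+1},\quad M_{n+1}=\kappa_n^{-1},\quad\delta_n^{-1}\quad\text{are all }a_n^{o(1)} .
\end{equation}

Abbreviate $\delta=\delta_n$ and $\kappa=\kappa_n$. Let $\chi_\epsilon$ be a smooth
function supported in $(\epsilon/2,1-\epsilon/2)$, equal to $1$ on $[\epsilon,1-\epsilon]$
and monotone on each side of $\frac12$, with
$\|\chi_\epsilon\|_{C^r}\le C_r\epsilon^{-r}$. Let $\eta$ be a $1$-periodic function
supported within $1/(2n)$ of $\Z$, such that
\[
 \eta(x)=x\ \text{ for }|x|\le\kappa^4,\qquad -\kappa^2\le\eta'\le1,\qquad
 \|\eta\|_{C^r}\le C_r\kappa^{4-4r}.
\]
It exists because returning to $0$ takes a length $O(\kappa^2)=o(1/n)$. For $0\le x\le1$ put
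\[
 P(x,y)=(1-\delta)\,\eta(x)\chi_\kappa(y)\Big(\frac12-y\Big)
 +\frac1{q_n}\chi_{1/n}(x)\chi_{1/n}(y)\Big(\frac{x^3}3-\frac{x^2}2\Big),
\]
and extend periodically. The two terms have disjoint supports. The derivative of
$\chi_\kappa(y)(\frac12-y)$ lies between $-1$ and $C/\kappa$, and the mixed derivative of
the second term is $O(n^2/q_n)$. Hence $1+\partial_1\partial_2P\ge\delta$.

Choose a smooth $v_n:[0,1]\to[0,q_n]$, with $\|v_n\|_{C^r}\le C_rq_nn^r$, equal to $\frac12$
for $|y-\frac12|\le1/n$ and to $q_ny$ for $|y-\frac12|\ge2/n$. Define
\[
 h_n=U_{v_n}G_P,\qquad H_n=\beta_{M_n}^{3L_n},\qquad\Gamma_n=H_nh_n .
\]
By \eqref{E:gen} and \eqref{E:tame},
\begin{equation}\label{E:h}
 |h_n^{\pm1}|_r=a_n^{o(1)} .
\end{equation}
Near $\partial X$ the map $h_n$ commutes with all $S_t$. The first term of $P$ gives
\begin{equation}\label{E:gate}
 h_n(x,y)=z_*+\big(x/\delta,\ \delta(y-\tfrac12)\big)\qquad
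 \text{for }|x|\le\delta\kappa^4,\ \ \kappa\le y\le1-\kappa .
\end{equation}
The second term shows that the first coordinate of $h_n(\theta,y)$ is $\theta^2+q_ny$
whenever $\theta,y\in[1/n,1-1/n]$ and $|y-\frac12|\ge3/n$.

We can now verify (c). Since $\bk$ preserves area, $H_n=\bk^{3L_n}$ outside a subset of $Q$
of area $O(L_n/M_n)=o(1)$. Up to a null set, the element of $\B_n$ containing
$\bk^{3L_n}(x,y)$ determines, and is determined by, the binary digits of $x$ in positions
$2L_n+1,\dots,4L_n$. Call it $\omega_n(x)$ and extend periodically. Then (c) holds, because
$\bar h_n$ preserves area. Also $\partial_2P=o(1)$, so $\Gamma_n$ changes the first
coordinate by at most $q_n+2$, as required in (d).

\subsection{From words to return maps}
Let $w_1,\dots,w_T$ be cellular maps with offsets $c_j$, where $20T\le a_n$. Put
$m_j=3(T-j)+1$, and call $S_{m_j+c_j}Q$ the $j$-th \emph{slot}. The slots lie in
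$1\le x\le3T$ and are separated by gaps of width at least $3/2$. Let $W$ be the
diffeomorphism of $X$ equal to $w_j$ on the $j$-th slot and to the identity elsewhere. Put
$\sigma_n(x,y)=(-\alpha_nx,y)$, and let $\widehat W\in\G_0$ be the periodic extension of
$\sigma_nW\sigma_n^{-1}$.

\begin{lemma}\label{L:return}
Let $F=\widehat WS_{\alpha_n}$ and $w=w_T\cdots w_1$. There is a diffeomorphism $\Psi$ of
$X$ with constant Jacobian, equal to $\sigma_n$ for $3T-1/\alpha_n\le x\le1$, such that
\[
 \Psi^{-1}F\Psi=S^{-1},\qquad\Psi^{-1}F^{a_n}S^{-1}\Psi=wS_{\alpha_{n+1}} .
\]
\end{lemma}

\begin{proof}
Conjugation by $\sigma_n^{-1}$ turns $S^{-1}$ into $R=S_{1/\alpha_n}$. It turns $F$ into
$F_*=W_*S^{-1}$, where $W_*$ is the $R$-periodic extension of $W$. The map $W_*$ preserves
each slot and each of its $R$-translates. So every orbit of $F_*$ runs from $+\infty$ to
$-\infty$, and meets each of these sets, and $Q$, exactly once. Define $\Psi_*$ by
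$\Psi_*S^{-k}=F_*^k$ on $Q$, for $k\in\Z$. It is a bijection with $\Psi_*S^{-1}=F_*\Psi_*$,
and it is the identity for $3T-1/\alpha_n\le x\le1$. Hence it is an area preserving
diffeomorphism.

Let $z\in Q$ and $k=\lfloor3/(2\alpha_n)\rfloor$. Each $w_j$ moves points horizontally by at
most $1$. So in its first $k$ steps the orbit of $z$ visits the $R^{-1}$-translates of the
slots, in the order $j=1,\dots,T$, and no other translates. As $R^{-1}w_jR$ commutes with
$S$, we get $F_*^kz=R^{-1}wRS^{-k}z$. The image of this point under $R$ lies in the region
where $\Psi_*=\id$. Thus $\Psi_*^{-1}R\Psi_*=wR$ on $S^{-k}Q$. Both sides commute with $S$,
so they agree everywhere. Take $\Psi=\sigma_n\Psi_*$ and use $S^{-a_n}R=S_{\alpha_{n+1}}$.
\end{proof}

\subsection{From long words to short words}\label{S:short}
Let $s_n$ be the largest integer with $2^{s_n}\le\delta_n^2/(6T_{n+1}\alpha_n)$. By
\eqref{E:tame}, $2\le s_n\le\log_2a_n\le L_n$. Let $\nu$ be an absolute bound for the number
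of types of letters in $E^{\pm1}$ and $\beta_M^{\pm1}$ together. We look for $g_n$ in the
form $g_n=w^{(n)}S_{\alpha_n}$, where
\begin{equation}\label{E:word}
\begin{aligned}
 w^{(n)}&=H_n\cdot Z_n\cdot\zeta_n'\zeta_n''\cdot
          \big(S_{\alpha_n}H_n^{-1}S_{\alpha_n}^{-1}\big),\\
 Z_n&=\prod_{i=1}^{3\nu}E^{-s_n}A_{n,i}E^{s_n}B_{n,i}.
\end{aligned}
\end{equation}
Here $\zeta_n'\zeta_n''=\zeta_n$ is the factorization of lemma \ref{L:frag}. The cellular
maps $A_{n,i}$, $B_{n,i}$, $\zeta_n'$, $\zeta_n''$ are still to be chosen. We call them the
\emph{small factors}.

Expand $H_n^{\pm1}$ and $E^{\pm1}$ into letters. Conjugating a letter of $H_n^{-1}$ by
$S_{\alpha_n}$ only translates its profile $u$. As $\alpha_n\le1/M_n$, the result is a
letter of the same type with margin $1/M_n$. So $w^{(n)}$ is a word in small factors and in
letters of at most $\nu$ types with margin $1/M_n$. \emph{Its letters and their positions
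do not depend on the choice of the small factors.}

By lemma \ref{L:baker} and \eqref{E:h}, there is an absolute integer $K_0$, independent of
$K$, such that for large $n$ both the length of this word and $\log_2\Lip(\Gamma_n)$ are at
most $L_n^{K_0}$. We fix $K=K_0+2$, and pad the word with identity maps to length $T_n$.
Since
\[
 L_n-\sum_{j<n}L_j^{K_0}\ \ge\ L_{n-1}^{K_0+2}-L_{n-1}^{K_0+1}\to\infty,
\]
the last assertion of (d) holds.

Apply the construction preceding lemma \ref{L:return} to the word $w^{(n+1)}$, with
$T=T_{n+1}$. It gives a map $W_n=W_n'W_n''$, where $W_n'$ acts in the slots occupied by
letters and $W_n''$ in those occupied by small factors. The map $W_n'$ is already
determined. The next lemma is the key point of the construction.

\begin{lemma}\label{L:compress}
One can choose $A_{n,i}$ and $B_{n,i}$, supported in $N_{\delta_n}$, such that
\[
 Z_n=h_n\widehat W_n'h_n^{-1},\qquad|A_{n,i}|_r+|B_{n,i}|_r\le a_n^{-1}a_n^{o(1)} .
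\]
Moreover $Z_n$ is supported in the $S$-translates of $N_{\delta_n}$.
\end{lemma}

\begin{proof}
Write $\delta,\kappa,s,T$ for $\delta_n,\kappa_n,s_n,T_{n+1}$. The support of $W_n'$ lies in
$[0,3T]\times[\kappa,1-\kappa]$, and $3T\alpha_n\le\delta\kappa^4$ by \eqref{E:tame}. By
\eqref{E:gate}, on this rectangle $h_n\sigma_n$ is the affine map
\[
 \lambda(x,y)=z_*+\big(-\alpha_nx/\delta,\ \delta(y-\tfrac12)\big).
\]
So $h_n\widehat W_n'h_n^{-1}$ is the periodic extension of $\lambda W_n'\lambda^{-1}$, which
is supported in $N_\delta$. For the rest of the proof we work in $\R^2$ and extend maps by
the identity.

\textbf{Step 1:} \emph{One commutator for each type.}
Let $[V_{u_j},U_v]^{\pm1}$, $j\in I$, be the letters of $w^{(n+1)}$ of a given type. Put
$u=\sum_{j\in I}u_j(\cdot-m_j)$. The shear with profile $u_j(\cdot-m_j)$, and its conjugate
by $U_v$, are supported in $m_j-1<x<m_j+2$. These strips are disjoint. So the product of
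these letters, placed in their slots, is $[V_u,U_v]^{\pm1}$. Thus $W_n'$ is a product of at
most $\nu$ such maps.

We will find $A$ and $B$, supported in $N_\delta$ and satisfying the stated bound together
with their inverses, such that
\begin{equation}\label{E:goal}
 \lambda[V_u,U_v]\lambda^{-1}=[E^{-s}AE^s,B].
\end{equation}
This suffices: allowing identity maps as small factors, the right side and its inverse are
each a product of three blocks of the form appearing in $Z_n$.

\textbf{Step 2:} \emph{The small factors.}
Use coordinates centered at $z_*$. The maps $V=\lambda V_u\lambda^{-1}$ and
$U=\lambda U_v\lambda^{-1}$ are
\[
 V(x,y)=\Big(x,\ y+\delta u\big(-\tfrac{\delta x}{\alpha_n}\big)\Big),\qquad
 U(x,y)=\Big(x-\tfrac{\alpha_n}\delta v\big(\tfrac12+\tfrac y\delta\big),\ y\Big).
\]
By the choice of $s$, the support of $V$ lies in the strip $2^s|x|\le\delta/2$, and the
number $\mu=2^{-s}\delta/\alpha_n$ lies in $[6T/\delta,12T/\delta]$.

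Since the profiles have integral zero, $u$ and $v$ have primitives $\hat u$ and $\hat v$
supported in $[0,3T]$ and $[0,1]$. Their $C^r$ norms are $a_n^{o(1)}$, by lemma
\ref{L:baker} and \eqref{E:tame}. Fix $\chi\in C_c^\infty((-1,1))$ equal to $1$ on
$[-\frac12,\frac12]$. Let $A$ and $B$ be the maps with the generating functions
\[
 -\alpha_n\,\hat u(-\mu x)\,\chi(y/\delta)\qquad\text{and}\qquad
 \alpha_n\,\chi(x/\delta)\,\hat v\big(\tfrac12+\tfrac y\delta\big).
\]
Both are supported in $N_\delta$, and \eqref{E:gen} gives the required bounds. Put
$\Lambda(x,y)=(2x,y/2)$. As $\alpha_n/\delta\le\delta/4$, we have
\[
 A=\Lambda^sV\Lambda^{-s}\ \text{ for }|y|\le\delta/2,\qquad
 B=U\ \text{ for }|x|\le\delta/4 .
\]
In particular $B=U$ on $\supp V$.

\textbf{Step 3:} \emph{The identity.}
We claim that $E^{-s}AE^s=V$ on $N_\delta$. Let $z=(x,y)\in N_\delta$. If $2^s|x|\le\delta$,
the first $s$ iterates of $z$ and of $Vz$ under $\Lambda$ stay in
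$N_{2\delta}\subset N_{\delta_*}$. Hence $AE^sz=\Lambda^sVz=E^sVz$. If $2^s|x|>\delta$, then
$Vz=z$. In this case $E^sz\notin N_\delta$ by lemma \ref{L:saddle}(ii), so $A$ fixes $E^sz$.
This proves the claim.

A conjugate $gg'g^{-1}$ depends only on $g'$ and on the restriction of $g$ to $\supp g'$.
Using this twice,
\[
 [E^{-s}AE^s,B]=(VBV^{-1})B^{-1}=V(BV^{-1}B^{-1})=[V,U],
\]
which is \eqref{E:goal}.
\end{proof}

\subsection{To an infinite sequence of renormalizations}
Only the maps $\zeta_n$ remain to be chosen. The map $W_n''$ now depends only on
$\zeta_{n+1}$. Put
\[
 \Phi_n(\zeta_{n+1})=h_n\widehat W_n''S_{\alpha_n}h_n^{-1}S_{\alpha_n}^{-1}.
\]
This lies in $\G_0$, because the mean displacement is a homomorphism and $h_n$ commutes with
translations near $\partial X$. On a $C^1$ neighborhood of the identity in $\G_0$, the map
$\Phi_n$ is continuous for the $C^\infty$ topology and takes $C^r$-bounded sets to
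$C^r$-bounded sets.

\begin{lemma}\label{L:fixed}
If $n_0$ is large, there are $\zeta_n\in\G_0$, $n\ge n_0$, with
$|\zeta_n|_1\le a_n^{-1/2}$ and $\zeta_n=\Phi_n(\zeta_{n+1})$.
\end{lemma}

\begin{proof}
Fix $r\ge1$ and suppose that $|\zeta_{n+1}|_r\le a_{n+1}^{-1/2}$. For large $n$, lemmas
\ref{L:frag} and \ref{L:compress} bound every small factor of $w^{(n+1)}$ by
$C_ra_{n+1}^{-1/2}$ in $|\cdot|_r$. The slots are disjoint, so by \eqref{E:scales}
\[
 |\widehat W_n''|_r\le C_ra_n^ra_{n+1}^{-1/2}\le a_n^{-1}.
\]
By \eqref{E:conj} and \eqref{E:h}, $|\Phi_n(\zeta_{n+1})|_r\le a_n^{-1}a_n^{o(1)}$. So there
is $n(r)$ such that
\begin{equation}\label{E:invariant}
 n\ge n(r),\ \ |\zeta|_r\le a_{n+1}^{-1/2}\quad\Longrightarrow\quad
 |\Phi_n(\zeta)|_r\le a_n^{-1/2}.
\end{equation}

Take $n_0\ge n(1)$. For $n_0\le n\le N$ put $\zeta_n^N=\Phi_n\circ\dots\circ\Phi_N(\id)$.
By \eqref{E:invariant} with $r=1$, this is defined and $|\zeta_n^N|_1\le a_n^{-1/2}$. For
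fixed $n$ and $r$, the sequence $|\zeta_n^N|_r$ is bounded in $N$. For $n\ge n(r)$ this is
\eqref{E:invariant}, and for smaller $n$ we apply finitely many further maps $\Phi_j$. By
the Arzel\`a--Ascoli theorem and a diagonal argument, along some sequence $N\to\infty$ each
$\zeta_n^N$ converges in $C^\infty$. The limits have the required properties.
\end{proof}

Now $g_n$ is defined for all $n\ge n_0$. Put $F_n=\widehat W_nS_{\alpha_n}$. Lemmas
\ref{L:compress} and \ref{L:fixed} give $h_nF_nh_n^{-1}=Z_n\zeta_nS_{\alpha_n}$. So by
\eqref{E:word},
\begin{equation}\label{E:g}
 g_n=H_nZ_n\zeta_nS_{\alpha_n}H_n^{-1}=\Gamma_nF_n\Gamma_n^{-1}.
\end{equation}
The maps $H_n$ and $Z_n$ preserve each $S^iQ$, and $\zeta_nS_{\alpha_n}$ moves points by less
than $1$. This completes the proof of (d). Let $\Psi_n$ be given by lemma \ref{L:return}
for $F_n$, and put $\Xi_n=\Gamma_n\Psi_n$. Then
\begin{equation}\label{E:renorm}
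 \Xi_n^{-1}g_n\Xi_n=S^{-1},\qquad\Xi_n^{-1}g_n^{a_n}S^{-1}\Xi_n=g_{n+1}.
\end{equation}

\subsection{To the annulus}
Let $n=n_0$, which we take large and even. Put
\[
 \Delta=H_n^{-1}S^{q_n}g_n^{q_{n-1}}H_n=S^{q_n}(Z_n\zeta_nS_{\alpha_n})^{q_{n-1}},\qquad
 \ell=q_n+q_{n-1}\alpha_n .
\]
We first conjugate $\Delta$ to $S_\ell$. We have $q_{n-1}a_n^{-1/2}=o(1)$, and $Z_n$ is the
identity within distance $1/4$ of the segment $x=0$. So near this segment $\Delta=gS_\ell$,
where $g=(\zeta_nS_{\alpha_n})^{q_{n-1}}S_{\alpha_n}^{-q_{n-1}}$ lies in $\G_0$ and has small
$|g|_1$. Multiply the generating function of $g$ by a fixed function of $x$ equal to $0$ for
$x\le1$ and to $1$ for $x\ge2$. We obtain an area preserving diffeomorphism $\Theta_0$ which
is the identity near $x=0$ and satisfies $\Theta_0S_\ell=\Delta\Theta_0$ there.

It maps $[0,\ell]\times[0,1]$ onto the region between the segment $x=0$ and its image under
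$\Delta$. This is a fundamental domain, since $\Delta$ moves every point to the right by at
least $q_n-2q_{n-1}>0$. So the restriction of $\Theta_0$ to $[0,\ell]\times[0,1]$ extends to
an area preserving diffeomorphism $\Theta$ of $X$ with $\Theta S_\ell=\Delta\Theta$. Along
$\partial X$ it agrees with the identity to infinite order.

Define $\pi_n$ as $\Theta^{-1}H_n^{-1}$ followed by $(x,y)\mapsto(x/\ell\bmod1,\,y)$. Its
deck group is generated by $S^{q_n}g_n^{q_{n-1}}$. Let $f$ be the diffeomorphism of $\A$
induced by $S^{p_n}g_n^{p_{n-1}}$. It preserves area. The first identity in \eqref{E:cf}
gives (a) for $n=n_0$. The second shows that $f$ agrees with the rotation by $\alpha$ to
infinite order along $\partial\A$.

Finally, for all $n\ge n_0$ define $\pi_{n+1}=\pi_n\Xi_n$. By \eqref{E:renorm} and (a) at
level $n$,
\begin{gather*}
 \pi_{n+1}S=f^{-q_n}\pi_{n+1},\qquad
 \pi_{n+1}g_{n+1}=f^{a_nq_n+q_{n-1}}\pi_{n+1},\\
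 \Xi_n^{-1}S^{q_n}g_n^{q_{n-1}}\Xi_n=\big(S^{q_{n+1}}g_{n+1}^{q_n}\big)^{-1}.
\end{gather*}
So (a) holds for every $n$ by induction. Since $3T_{n+1}\alpha_n<n^{-3}$, for
$0\le\theta\le1-n^{-3}$ we have $\widehat W_n(\theta,y)=(\theta,y)$ and
$\Psi_n(-\theta/\alpha_n,y)=(\theta,y)$. With \eqref{E:g} this gives (b), and theorem
\ref{T:exist} is proved.\qed

\appendix
\section{}
\subsection{A saddle with slow returns}\label{S:saddle}
We arrange that both unstable branches of the saddle end at parabolic fixed points, near
which orbits are held for a long time.

\begin{proof}[Proof of lemma \ref{L:saddle}]
Let $\gamma$ be an odd increasing diffeomorphism of $\R$ with $\gamma(x)=2x$ near $0$,
$\gamma(x)>x$ on $(0,1)$ and $\gamma(x)=x$ for $x\ge1$. The map
\[
 (x,y)\mapsto\big(y,\ \gamma(y)+\gamma^{-1}(y)-x\big)
\]
preserves the arc $\{(x,\gamma(x)):|x|\le1\}$ and acts on it as $\gamma$. Near $0$ it is
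linear with eigenvalues $2$ and $\frac12$, and the arc is its unstable line. The endpoints
of the arc are fixed, with unipotent derivative. Conjugate by an element of $SL_2(\R)$ so
that the map becomes $(2x,y/2)$ near $0$. Linear shears generate $SL_2(\R)$, so the result
is a finite product of shears $V_u$ and $U_v$.

Conjugate again by $z\mapsto z_*+\rho z$ with $\rho$ small. To compute the product near the
arc, each profile is needed only within $O(\rho)$ of $\frac12$, where it has size $O(\rho)$.
Modify it elsewhere so that it has integral zero, is supported within $\frac1{20}$ of
$\frac12$, and is bounded by $\frac1{20}$. Given such a factor $V_u$, choose $v$ with
integral zero and $|v|\le\frac15$, supported within $\frac14$ of $\frac12$, and equal to
$\frac15$ within $\frac1{20}$ of $\frac12$. By \eqref{E:supp}, $[V_u,U_v]$ is a letter. It
equals $V_u$ on $N_{1/20}$, because $U_v^{-1}$ moves $N_{1/20}$ off the support of $V_u$.
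Horizontal shears are treated symmetrically. So a product of letters $E$ agrees with our
map near the arc. This gives (i). We take $\delta_*$ so small that the horizontal segment
through $z_*$ in $N_{\delta_*}$ lies in the arc.

For (ii), let $\delta<\delta_*/2$. The claim is clear if $2^s|x|\le\delta_*$. Otherwise
there is $j\le s$ such that $E^jz$ is within $\delta$ of a point $z'$ of
\[
 I=\{z_*+(x',0):\delta_*/2\le|x'|\le\delta_*\}.
\]
The forward iterates of $I$ converge uniformly to the endpoints of the arc, and stay a
positive distance from $z_*$. For a suitable norm, $E$ is $2^{1/(2t)}$-Lipschitz on a ball
about each endpoint. After a number of steps depending only on $t$, the iterates of $I$ lie
in the concentric balls of half the radius. So for small $\delta$, induction on $i\le s$
gives
\[
 |E^{i+j}z-E^iz'|\le C(t)\,2^{i/(2t)}\delta\le C(t)\,\delta^{1/2}.
\]
Taking $i=s-j$ shows that $E^sz\notin N_\delta$ when $\delta$ is small.
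\end{proof}

\subsection{Approximating the baker's map}\label{S:baker}
The idea is to use letters to permute the boxes of a fine grid, and a small copy of $E$ to
change their shape.

\begin{proof}[Proof of lemma \ref{L:baker}]
Divide the plane into \emph{boxes} of side $\rho=M^{-2}$, labelled $(i,j)$ by column and
row. The \emph{core} of a box, row or column consists of its points at distance at least
$\rho/M$ from its boundary. A map \emph{realizes} a permutation of a set of boxes if it
translates the core of each onto the core of its image.

\textbf{Step 1:} \emph{Permutations.}
Let $j_0$ be the row just above $z_*$. Choose a profile $v$ supported in this row, equal to
$\rho$ on its core, with integral zero. We can arrange $|v|\le c/M$, with $c\ge1$ an
absolute integer, and $\|v\|_{C^r}\le C_rM^{3r}$. Let $\chi_i$ be translates of one function
with values in $[0,1]$, supported in column $i$ and equal to $1$ on its core, with the same
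$C^r$ bounds.

Let $\Omega_0$ be the set of boxes in $[10c/M,1-10c/M]^2$. Let $\Omega$ be $\Omega_0$
together with the next box to the right in row $j_0$. Let $i_0$ be the column whose left
edge is $x=5c/M$. For $(i,j)\in\Omega_0$ with $j\ne j_0$ put
\[
 u=(j-j_0)\rho\,(\chi_i-\chi_{i_0}).
\]
By \eqref{E:supp}, $[V_u,U_v]$ is a letter with margin $2/M$. The shear $U_v$ realizes a
shift of row $j_0$ by one box, and $V_u$ realizes shifts of columns $i$ and $i_0$. The
commutator of two permutations whose supports share exactly one point is a $3$-cycle. So
the letter realizes a $3$-cycle on $\{(i,j_0),(i+1,j_0),(i,j)\}$, together with a $3$-cycle
in columns $i_0$ and $i_0+1$, which miss $\Omega$.

These $3$-cycles generate a transitive group on $\Omega$, and a transitive group generated
by $3$-cycles is the alternating group. This group acts transitively by conjugation on the
set of all $3$-cycles, which has fewer than $|\Omega|^3$ elements. So each $3$-cycle is
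conjugate to a generator by a word of length less than $|\Omega|^3$. Each even permutation
is a product of at most $|\Omega|\le M^4$ such cycles. Hence every even permutation of
$\Omega$ is realized by at most $M^C$ letters of the two types $(v,\pm)$.

\textbf{Step 2:} \emph{Stretching.}
Group the boxes into $2\times2$ \emph{blocks}. Since $M$ is even, $b_0=z_*+[0,2\rho]^2$ is a
block. Let $E'$ be the conjugate of $E$ by the homothety with center $z_*$ and ratio
$2\rho/\delta_*$. It is a product of a bounded number of letters with the required margin
and bounds. It maps $b_0$ linearly onto the row of four boxes
$b_1=z_*+[0,4\rho]\times[0,\rho]$. Up to translations of the grid, $\bk$ acts in this same
way on every block of $Q$.

Let $\Omega_*\subset\Omega_0$ be a union of a bounded number of blocks containing $b_0$,
$b_1$ and $\supp E'$. Call a block $b$ \emph{regular} if $b\subset\Omega_0\setminus\Omega_*$
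and $\bk(b)\subset\Omega_0$. The other blocks of $Q$ have total area $O(1/M)$.

For each regular block $b$ in turn, exchange $b$ with $b_0$ box by box, apply $E'$, and
exchange the four boxes of $b_1$ with those of $b$. Both exchanges are even permutations,
which we realize by step 1. This leaves the cores in the other regular blocks pointwise
fixed. At the end, realize a permutation sending the four boxes of each regular $b$ to the
corresponding boxes of $\bk(b)$. It can be made even by using two boxes of $\Omega_*$.

Let $\beta_M$ be the product of all these maps. It agrees with $\bk$ at every point $z$ of
a regular block such that both $z$ and $\bk(z)$ lie in cores of boxes. The remaining points
of $Q$ have area $O(1/M)$.
\end{proof}

\subsection{\texorpdfstring{$\Lo$ is dense in $\R$}{Density of the rotation numbers}}
\label{S:dense}
The first condition in \eqref{E:class} makes $\alpha$ a Liouville number. The second gives
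$\log q_{n+1}\le q_n^{1/2}$ for large $n$, so $\alpha$ is a Brjuno number.

\begin{lemma}\label{L:dense}
Let $\epsilon(q)\ge0$ tend to $0$. Every open interval contains some $\alpha\in\Lo$ such
that, for each $k$, $|\alpha-p_n/q_n|<\exp(-kq_n^{\epsilon(q_n)})$ for all large $n$.
\end{lemma}

\begin{proof}
Choose the integer part and finitely many partial quotients so that $\alpha$ must lie in
the interval. Continue with
\[
 a_n=\Big\lceil\exp\big(q_n^{\epsilon(q_n)}(\log q_n)^2\big)\Big\rceil .
\]
Then $\log q_{n+1}\sim q_n^{\epsilon(q_n)}(\log q_n)^2$, which gives \eqref{E:class}. The
inequality follows from $|\alpha-p_n/q_n|<1/q_{n+1}$.
\end{proof}

\end{document}
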